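\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\co}[1]{\overline{#1}}
\newcommand{\leads}[1]{\rightsquigarrow_{#1}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Sp}{Sp}

\title{A Single-Exponential Time Exact Algorithm for\\ Pathwidth of Bounded-Degree Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on $n$-vertex graphs of maximum degree $\Delta$, a path decomposition of width at most $k$ can be found, whenever one exists, in deterministic time $\Delta^{\OO(k)} n^{\OO(1)}$.
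The pathwidth of bounded-degree graphs can therefore be computed exactly in single-exponential time.
The best previously published dependency on $k$ was $2^{\OO(k^2)}$, even on subcubic graphs, and goes back to the typical sequences of Bodlaender and Kloks [J.~Algorithms, 21 (1996)].
Our algorithm replaces typical sequences by a library of local moves. It rests on a counting lemma that keeps this library small.
\end{abstract}

\section{Introduction}
Many NP-hard problems can be solved in time $2^{\OO(k)} n^{\OO(1)}$ once a tree decomposition or a path decomposition of width $k$ is at hand.
One would like finding the decomposition to be no more expensive than using it.
For treewidth this is possible up to a constant factor in the width: Bodlaender et al.~\cite{BDDFLP} obtained a 5-approximation and Korhonen~\cite{Kor} a 2-approximation in time $2^{\OO(k)} n$.
The question behind these results is whether single-exponential time suffices for decompositions of \emph{optimal} width.
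Downey and Fellows~\cite{DF} raised it for treewidth, and Korhonen and Lokshtanov~\cite{KL} reached $2^{\OO(k^2)} n^4$ by developing the local improvement method of~\cite{Kor}.

We study this question for pathwidth. Table~\ref{tab:history} lists the earlier exact algorithms.
The fixed-parameter algorithms among them run dynamic programming over an approximate decomposition.
A state records the order in which the $\OO(k)$ vertices of a bag appear and disappear in the solution, together with a \emph{typical sequence} for each gap between two such events~\cite{BK}.
There are $2^{\Theta(k)}$ typical sequences, and this leads to the bound $2^{\OO(k^2)}$.
Bounding the degree does not reduce this count. It does not make the problem easy either, since pathwidth is NP-hard on planar graphs of maximum degree three~\cite{MS}.

\begin{table}[b]
\centering
\caption{Algorithms that decide in time $p(k) \cdot q(n)$ whether an $n$-vertex graph of maximum degree $\Delta$ has pathwidth at most $k$.}
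\label{tab:history}
\smallskip
\begin{tabular}{|c|c|c|}
\hline
Reference & $p(k)$ & $q(n)$\\
\hline
Ellis, Sudborough, and Turner~\cite{EST} & $\OO(1)$ & $n^{\OO(k^2)}$\\
Bodlaender and Kloks~\cite{BK}, Bodlaender~\cite{Bod} & $2^{\OO(k^3)}$ & $n$\\
Tamaki~\cite{Tam}, Nagamochi~\cite{Nag} & $\OO(1)$ & $n^{\OO(k)}$\\
F\"urer~\cite{Fur} & $2^{\OO(k^2)}$ & $n$\\
This paper & $\Delta^{\OO(k)}$ & $n^{\OO(1)}$\\
\hline
\end{tabular}
\end{table}

We obtain a single-exponential dependency for every fixed degree bound.

\begin{theorem}
\label{the:main}
Given an $n$-vertex graph of maximum degree at most $\Delta \ge 2$ and an integer $k \ge 1$, one can find a path decomposition of width at most $k$, or conclude that there is none, in deterministic time $\Delta^{\OO(k)} n^{\OO(1)}$.
\end{theorem}

Both hidden constants are absolute, so the dependency on $k$ is $2^{o(k^2)}$ as long as $\Delta = 2^{o(k)}$.
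On bounded-degree graphs the algorithm runs in polynomial time up to pathwidth $\OO(\log n)$, where the earlier bounds give $\OO(\sqrt{\log n})$.
The theorem also holds for linear-width, which is the parameter we work with.
It has two limitations: it does not settle the question for graphs of unbounded degree, and the dependency on $n$ is not linear.

We use several known ideas.
The uncrossing of sweeps in Sections~\ref{sec:preli} and~\ref{sec:moves} is the argument behind the commitment lemma of Tamaki~\cite{Tam}; see also~\cite{Kit,KN,Nag}.
It is the linear counterpart of the argument of Bellenbaum and Diestel~\cite{BD} that drives~\cite{Kor,KL}.
One step of Section~\ref{sec:count} is the standard way of enumerating important separators~\cite{CLL,Marx}.
Our contributions are the library of moves, its construction one edge at a time, and the counting lemma (Lemma~\ref{lem:main}).

We also mention some other related work.
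Bodlaender and Thilikos~\cite{BT} applied typical sequences to linear-width.
In polynomial time, pathwidth can be approximated within a factor $\OO(\log n)$~\cite{Anand}.
Tan~\cite{Tan} recently gave an exact algorithm with running time $2^{o(n)}$, which yields no bound in terms of $k$.

\paragraph{Outline of the algorithm}
We look for an ordering of the edges in which every prefix has at most $k$ boundary vertices.
A \emph{move} extends a prefix to a longer one whose boundary is no larger, without exceeding the budget $k$ on the way.
We build a library that offers a move for every prefix that has one, apart from prefixes that can be improved by moving backwards.
For the empty prefix such a move is a solution.

Edges are made available to the library one at a time.
A move that uses the newest edge $e$ has an instant at which $e$ is added, and from that instant the rest of the move can be recovered in both directions with older moves.
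We therefore grow a connected region $Z$ around $e$ by attaching older moves on either side.
The surroundings of $Z$ matter only through labels on its at most $2k$ boundary vertices.

The difficulty is that there may be $n^{\Omega(k)}$ regions.
We prove that among more than $\Delta^{\OO(k)}$ regions of equal size, there is one that can be enlarged safely whatever its surroundings are.
To show this, we assume that no region can be enlarged and describe an unknown region $Z$ by comparing it with known regions $Z'$.
The ordering of $Z'$ yields a system of disjoint paths. By following these paths forwards and backwards, we can describe the component of $Z \cap Z'$ at $e$ at a cost governed by the boundary vertices and path ends that we meet.
Some of these belong to $Z'$ and tell us nothing about $Z$.
But if $Z'$ is chosen at random among the remaining candidates, then by symmetry we meet just as many of those of $Z$ in expectation, and $Z$ has only $\OO(k)$ of them.

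Section~\ref{sec:preli} contains definitions and the reduction to linear-width.
Section~\ref{sec:moves} introduces moves and states the counting lemma, and Section~\ref{sec:count} proves it.
Section~\ref{sec:alg} presents the algorithm, and Section~\ref{sec:conc} discusses what remains open.

\section{Preliminaries}
\label{sec:preli}

\subsection{Notation}
Graphs may have parallel edges but no loops.
Let $G$ be a graph with edge set $E$.
For $X \subseteq E$, let $V(X)$ be the set of ends of edges in $X$, and put
\[
\co{X} = E \setminus X, \qquad \partial X = V(X) \cap V(\co X), \qquad f(X) = |\partial X|.
\]
The function $f$ is symmetric and submodular.
For $A \subseteq B$ we write $[A,B] = \{X : A \subseteq X \subseteq B\}$.
On such an interval $f$ has a unique largest minimizer, which can be computed in polynomial time.

An edge set is \emph{connected} if the subgraph it forms is connected.
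We abbreviate $X \cup \{e\}$ and $X \setminus \{e\}$ to $X+e$ and $X-e$.
A sequence of distinct edges is also regarded as a set, and its subsets inherit its order.

Let $A$ and $Y$ be disjoint edge sets.
The \emph{type of $Y$ at $A$} is the pair
\[
\big(V(Y) \cap V(A),\; V(Y) \cap V(\co{A \cup Y})\big).
\]
The union of these two sets is $\partial Y$, so $Y$ has at most $3^{f(Y)}$ types.
The type determines $f(A \cup X) - f(A)$ for all $X \subseteq Y$. We refer to this fact as \emph{locality}.

\subsection{Path decompositions and linear-width}
A \emph{path decomposition} is a sequence of vertex sets, called bags, such that each vertex occurs in a non-empty interval of bags and the ends of each edge occur in a common bag.
Its width is one less than the size of its largest bag, and \emph{pathwidth} is the least possible width.

For $A \subseteq B$, a \emph{sweep from $A$ to $B$} is an ordering of $B \setminus A$.
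Its \emph{states} are the sets $A \cup X$ for the prefixes $X$, including $A$ and $B$. Its \emph{width} is the largest value of $f$ on a state.
It is a sweep \emph{in} $U$ if $B \setminus A \subseteq U$.
The \emph{linear-width} of $G$ is the least width of a sweep from $\emptyset$ to $E$.
The following reduction is standard in graph searching; compare~\cite{BS}.

\begin{lemma}
\label{lem:double}
Let $H$ be a connected graph with at least one edge, and let $G$ be obtained from $H$ by doubling every edge.
Path decompositions of $H$ of width at most $k-1$ and sweeps from $\emptyset$ to $E(G)$ of width at most $k$ can be converted into each other in polynomial time.
\end{lemma}
\begin{proof}
Given a sweep, take the boundaries of its states as bags.
Each vertex occurs in a non-empty interval of them, and both ends of an edge lie in the bag that follows its first copy.
Given a path decomposition, sort the edges by the first bag containing both ends.
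If a prefix ends with an edge assigned to bag $j$, then each of its boundary vertices lies in a bag of index at most $j$ and in a bag of index at least $j$, and hence in bag $j$.
\end{proof}

Components can be treated separately.
So from now on $G$ is a connected graph with $m \ge 1$ edges and maximum degree at most $\Delta \ge 2$, and we seek a sweep from $\emptyset$ to $E$ of width at most $k \ge 1$.

\subsection{Uncrossing}
If we unite or intersect all states of a sweep with a fixed set and delete repetitions, we get a sweep again.
The next lemma says when this does not increase the width.

\begin{lemma}
\label{lem:uncross}
Let $A \subseteq B$.
If $B$ minimizes $f$ on $[A,B]$, then $f(X \cup B) \le f(X)$ for all $X \supseteq A$.
If $A$ minimizes $f$ on $[A,B]$, then $f(X \cap A) \le f(X)$ for all $X \subseteq B$.
\end{lemma}
\begin{proof}
We have $f(X \cup B) \le f(X) + f(B) - f(X \cap B)$ and $X \cap B \in [A,B]$. The second claim follows by taking complements.
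\end{proof}

\section{Local moves}
\label{sec:moves}

\subsection{Descents and moves}
\begin{definition}
Let $A \subseteq E$ and $d \ge 0$.
A non-empty sequence $Y$ of edges outside $A$ is a \emph{$d$-descent at $A$} if $f(A \cup Y) \le f(A)$, and $f(A \cup X) \le f(A) + d$ for every prefix $X$ of $Y$.
It is a \emph{$d$-move at $A$} if in addition
\begin{enumerate}
\item $f(A \cup X) \ge f(A \cup Y)$ for every $X \subseteq Y$, and
\item $f(A \cup X) \ge f(A)$ for every $X \subseteq Y$ that avoids the last edge of $Y$.
\end{enumerate}
We write $A \leads{d} B$ if $B$ is obtained from $A$ by adding zero or more $d$-moves one after another.
\end{definition}

Since $f$ is symmetric, a move at $\co A$ can be read as a way of removing edges from $A$.

\begin{lemma}
\label{lem:moves}
The following hold.
\begin{enumerate}
\item[(a)] From a $d$-descent at $A$ one can extract in polynomial time a connected subsequence that is a $d$-move at $A$.
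\item[(b)] If $Y$ is a $d$-move at $A$, $A \subseteq A'$, and $Y \not\subseteq A'$, then $Y \setminus A'$ is a $d$-descent at $A'$.
\item[(c)] If $A \leads{d} B$ and $A \subseteq A'$, then $A' \leads{d} A' \cup B$. In particular, $B$ minimizes $f$ on $[A,B]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $P$ be the shortest prefix that has a non-empty subset $X$ with $f(A \cup X) \le f(A)$, and let $Y$ be a non-empty subset of $P$ minimizing $f(A \cup Y)$.
Every non-empty subset of $P$ that avoids the last edge of $P$ strictly increases $f$.
So $Y$ contains this edge and satisfies conditions 1 and 2.
It is connected, because the changes of $f$ caused by its components add up.
As $A \cup Y$ minimizes $f$ on $[A \cup Y, A \cup P]$, Lemma~\ref{lem:uncross} gives the bound on its prefixes.

(b) For a prefix $X$ of $Y$, submodularity gives
\[
f(A' \cup X) - f(A') \le f(A \cup X) - f(A \cup (X \cap A')).
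\]
The right-hand side is at most $d$ if $X \ne Y$, by condition 2, and at most $0$ if $X = Y$, by condition 1.

(c) For each move $Y$ on the way from $A$ to $B$, apply (b) and (a) repeatedly until all of $Y$ has been added. Taking $A' \in [A,B]$ gives $f(B) \le f(A')$.
\end{proof}

We give a name to the procedure in (c).
To \emph{absorb} a sequence $Y$ at a set with parameter $d$, check that the edges of $Y$ not yet added form a $d$-descent, extract a move by (a), add it, and repeat until all of $Y$ has been added.
The procedure fails if a check fails. By (b) it succeeds at $A'$ whenever $Y$ is a $d$-move at a subset of $A'$.

\subsection{Plans}
Fix a set $U \subseteq E$ and an edge $e \notin U$. In the algorithm, $U$ consists of the edges that are already available and $e$ is the next one.

\begin{definition}
Let $Z$ be connected, with $e \in Z \subseteq U+e$.
A \emph{$d$-plan for $Z$} is a sweep of width at most $k$ from a set $A$ disjoint from $Z$ to $A \cup Z$, of the following form.
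Let $M$ be its last state that avoids $e$.
The edges after $e$ form consecutive $d$-moves starting at $M+e$, and the edges before $e$, read backwards, form consecutive $d$-moves starting at $\co M$.
The \emph{type} of the plan is the type of $Z$ at $A$, and its \emph{height} is its width minus $f(A)$.
\end{definition}

A plan is always given with its partition into moves.
A set $Z$ that has a plan satisfies $f(Z) \le f(A) + f(A \cup Z) \le 2k$.
By locality, a plan of height $h$ can be transferred to any set $A'$ with $f(A') + h \le k$ at which $Z$ has the same type.

Suppose that $Y$ is a $d$-move at the set $Z$ itself.
Both $A \cup Z$ and $\co A$ contain $Z$, so by Lemma~\ref{lem:moves} the part $Y \setminus A$ can be added at the end of the plan and the part $Y \cap A$ at its beginning.
This works for every $A$, so $Z$ can be replaced by $Z \cup Y$ without knowing its surroundings.
Our main lemma says that in a large family such a replacement is always available.

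\begin{lemma}
\label{lem:main}
Let $\mathcal F$ be a family of distinct sets of the same size, each given with a $d$-plan.
In time polynomial in $m$ and $|\mathcal F|$, one can either find $Z \in \mathcal F$ and a connected $d$-move $Y \subseteq U$ at $Z$, or conclude that $|\mathcal F| \le \Delta^{\OO(k)}$.
\end{lemma}

Note that a move at a non-empty set shares a vertex with that set, because $G$ is connected. Hence $Z \cup Y$ is connected.

\section{Amortized counting of plans}
\label{sec:count}
In this section we prove Lemma~\ref{lem:main}.
We first turn a plan into a hierarchy of blocks joined by disjoint paths. We then use the hierarchy to give short descriptions of subsets, and finally apply these descriptions to randomly chosen members of $\mathcal F$.

\subsection{Blocks and wirings}
For an edge sequence $Y$, sets $L,R \subseteq V(Y)$, and $X \subseteq Y$, let
\[
S(X) = (L \cup V(X)) \cap (R \cup V(Y \setminus X)), \qquad g(X) = |S(X)|.
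\]
The function $g$ is submodular, with $g(\emptyset) = |L|$ and $g(Y) = |R|$.
In the subgraph formed by $Y$, every set $S(X)$ separates $L$ from $R$, and every vertex set separating $L$ from $R$ contains some $S(X)$.
By Menger's theorem, $\min g$ is the maximum number of vertex-disjoint paths from $L$ to $R$.

\begin{definition}
A \emph{block} is a non-empty edge sequence $Y$ together with sets $L,R \subseteq V(Y)$ such that $\partial Y \subseteq L \cup R$ and $|L| = |R| = \min g$.
Its \emph{excess} $\ex(Y)$ is the maximum of $g(X) - |L|$ over the prefixes $X$ of $Y$.
It is \emph{tight} if $g(X) > |L|$ for all non-empty $X \subsetneq Y$.
The vertices of $L \cap R$ are called \emph{passing}.
\end{definition}

We write $L(Y)$ and $R(Y)$ when the block has to be named, and we put
\[
\iota(Y) = \min\{|L \setminus \partial Y|,\, |R \setminus \partial Y|\}.
\]
For each block we fix $|L|$ disjoint paths directed from $L$ to $R$, and call them its \emph{paths}. A passing vertex forms a path by itself.
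A tight block is connected. If it has at least two edges, then no edge has both ends in $L$ or both ends in $R$.
A block with one edge has excess $0$.

A \emph{wiring} of $Z$ is a sequence of blocks that partition $Z-e$, such that $V(Y) \cap V(Y') \subseteq R(Y) \cap L(Y')$ whenever $Y$ precedes $Y'$.
Thus a vertex is passing in every block containing it, except possibly the first and the last.
It is a \emph{tip} if it belongs to $L$ in its first block or to $R$ in its last block.
A path edge entering a vertex lies in the first block of that vertex, and a path edge leaving it lies in the last.
Hence the paths of all blocks join up into vertex-disjoint directed paths, which we call \emph{strands}. Every strand starts and ends at a tip.

We use two operations on wirings.

\paragraph{Splitting}
Suppose $g(X) = |L|$ for a non-empty $X \subsetneq Y$, and let $X' = Y \setminus X$.
Replace $Y$ by the block $X$ with the sets $L \cap V(X)$ and $S(X) \cap V(X)$, followed by the block $X'$ with the sets $S(X) \cap V(X')$ and $R \cap V(X')$.
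Up to additive constants, the functions $g$ of the two parts are the restrictions of $g$ to $[\emptyset, X]$ and $[X,Y]$.
So both parts are blocks, and the argument of Lemma~\ref{lem:uncross} shows that their excess is at most $\ex(Y)$.
The result is a wiring with the same tips.
A vertex of $L$ stays in $L$ in each part containing it, and a vertex that newly enters $L$ lies in the boundary of its part. The same holds for $R$.

\paragraph{Refining}
Let $Y$ be tight with at least two edges.
Add to $L$ an end of the first edge that is not yet in $L$, and add to $R$ an end of the last edge that is not yet in $R$.
By tightness the result is a block.
The value of $g$ on non-empty proper prefixes is unchanged, so the excess drops by one.
Then split until all parts are tight. The parts are the \emph{children} of $Y$.
This operation creates at most two tips.

\medskip
Starting from a wiring with tight blocks and refining as long as possible, we obtain a forest of blocks, the \emph{hierarchy} of the wiring.
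Its roots have depth $0$. It has polynomial size and can be computed in polynomial time.
We will use the following observation twice. If a set of blocks of the hierarchy is closed under taking ancestors, then its minimal members occur in a common wiring, and its size is at most the sum of $\text{depth}+1$ over these members.

\begin{lemma}
\label{lem:hier}
From a $d$-plan for $Z$ one can compute in polynomial time a wiring of $Z$ with tight blocks and $\OO(k)$ tips, such that every block $Y$ of depth $j$ in its hierarchy satisfies the following.
\begin{enumerate}
\item[(a)] All vertices of $V(Y) \cap \partial Z$ are passing.
\item[(b)] We have $\ex(Y) \le d$. If $|Y| \ge 2$, then $\ex(Y) + \iota(Y) \le d - \max\{j-1,0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first turn the moves of the plan into blocks.
Let $Y$ be a move after $e$, made at the state $P$. Let $y$ be its last edge and $(L,R)$ its type at $P$.
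Then $g(X) - |L| = f(P \cup X) - f(P)$.
By condition 1 of a move there are $|R|$ disjoint paths from $L$ to $R$.
By condition 2 there are $|L|$ disjoint paths from $L$ to $R \cup V(\{y\})$, since for this larger target the separator belonging to $X$ contains $S(X-y)$.
Augmenting the first system of paths keeps its end vertices.
So we can make $Y$ a block by adding $f(P) - f(P \cup Y)$ ends of $y$ to $R$.
This does not change $g$ on proper prefixes, so the excess is at most $d$.
Moves before $e$ are treated symmetrically, by adding ends of the first edge to $L$.

In the order of the plan these blocks form a wiring.
Each tip lies in $\partial Z$, is an end of $e$, or is one of the at most $2k$ added vertices.
Split until all blocks are tight. At this point every block has $\iota = 0$.

Let $\sigma(Y)$ be the number of vertices of $V(Y) \cap \partial Z$ that are not passing in $Y$.
Refine blocks as long as there is one with at least two edges whose depth, counted from the present wiring, is less than $3\sigma(Y)$.
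The values of $\sigma$ in any wiring sum to at most $2 f(Z) \le 4k$. By the observation above, at most $12k$ blocks are refined.

Now consider a resulting block $Y$.
For each vertex counted by $\sigma(Y)$, add that vertex to both $L$ and $R$. If it has a predecessor on a path of $Y$, add the predecessor to $R$, and if it has a successor, add the successor to $L$.
Cutting the paths at these vertices shows that $Y$ is still a block.
Both $L$ and $R$ grow by the same number $t \le 2\sigma(Y)$, and $g$ grows by at most $2t$, so the excess grows by at most $2\sigma(Y)$.
Split again until all blocks are tight. This is the required wiring. It has $\OO(k)$ tips, and (a) holds throughout its hierarchy.

For (b), we first show that $\iota(Y) \le 1$ for every block $Y$ of the hierarchy with $|Y| \ge 2$.
A vertex $v \in L(Y) \setminus \partial Y$ has all of its edges in $Y$, so it was added to $L$ explicitly at some point.
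It was not added as a successor, because then $Y$ would have an edge with both ends in $L$.
So it was added as an end of the first edge of a block containing $Y$, and that edge is also the first edge of $Y$.
Only one end of this edge lies in $L(Y)$, which proves the claim.

Consider a root with at least two edges, and let $j'$ be the depth reached in the preliminary refinement by the block it comes from.
If $j' = 0$, then $\sigma = 0$, and the root has $\iota = 0$ and excess at most $d$.
If $j' \ge 1$, then $j' \ge 3\sigma$, and the excess is at most $d - j' + 2\sigma \le d-1$.
Finally, a block of depth $j \ge 1$ has excess at most $d-j$.
\end{proof}

For each set $Z$ with a given plan we fix this wiring and its hierarchy.
The set $\Sp(Z)$ of \emph{special vertices} consists of $\partial Z$ and the tips of this wiring. It has size $\OO(k)$.

\subsection{Closed sets}
In this subsection and the next, $Z$ is a set with a $d$-plan, and all blocks belong to its hierarchy.

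\begin{definition}
Let $e \in T \subseteq Z$.
For a block $Y$, let $Y^T$ be the largest set $X \subseteq Y \setminus T$ minimizing $f(T \cup X)$.
The block $Y$ is \emph{loose} if $Y^T \ne \emptyset$.
The set $T$ is \emph{closed in $Z$} if there is no block $Y$ for which $Y \setminus T$, the reverse of $Y \setminus T$, or $Y^T$ is a $d$-descent at $T$.
\end{definition}

Closedness can be tested in polynomial time.
A block is loose exactly when some non-empty $X \subseteq Y \setminus T$ satisfies $f(T \cup X) \le f(T)$. So the ancestors of a loose block are loose.

\begin{lemma}
\label{lem:pass}
Let $T$ be closed in $Z$, let $K \subseteq T$, and let $Y$ be a block.
If $L \subseteq V(K)$ and all edges incident with $L \setminus R$ lie in $K \cup Y$, then $Y \subseteq T$.
The same holds with $L$ and $R$ exchanged.
\end{lemma}
\begin{proof}
Let $T_Y = T \cap Y$. We claim that every $X \subseteq Y$ satisfies
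\[
f(T \cup X) - f(T) \le g(T_Y \cup X) - g(T_Y) \le g(X) - g(X \cap T_Y) \le g(X) - |L|.
\]
Only the first inequality needs an argument, and we check it vertex by vertex.
A vertex outside $R$ contributes the same to both sides; for vertices of $L \setminus R$ this uses the hypothesis.
A vertex of $R$ contributes at least $0$ to the right. It contributes $1$ to the left only if it lies in $V(X) \setminus V(T)$, and then it is not in $L$ and contributes $1$ to the right as well.

If $Y \setminus T$ were non-empty, it would therefore be a $d$-descent at $T$. The second statement follows in the same way from the reverse order.
\end{proof}

The next lemma explains why we refine. A deep block has small excess, so it can be loose only if it meets much of the boundary of $T$.

\begin{lemma}
\label{lem:loose}
If $T$ is closed in $Z$, then every loose block has at least two edges, and there are at most $12\,|\partial T \setminus \partial Z|$ loose blocks.
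\end{lemma}
\begin{proof}
Let $Y$ be a loose block of depth $j$, and let $W = Y^T$.
If $|Y| = 1$, then $W$ is a $0$-descent at $T$. So $|Y| \ge 2$.

Call a vertex of $V(W)$ \emph{inner} if all of its edges lie in $W$, and \emph{new} if it lies in $\partial(T \cup W) \setminus \partial T$.
All other vertices of $V(W)$ lie in $\partial T$.
Let $D$ be the set of those vertices of $V(W) \cap \partial T$ that are not passing in $Y$ or do not lie in $\partial(T \cup W)$.
By Lemma~\ref{lem:hier}(a), $D \subseteq \partial T \setminus \partial Z$.
Since $f(T \cup W) \le f(T)$, there are at most $|D|$ new vertices.

At most $\iota(Y)$ paths of $Y$ consist entirely of inner vertices.
Any other path with an inner vertex has no passing vertex, so it contains a new vertex or a vertex of $D$.
Thus at most $\iota(Y) + 2|D|$ paths contain an inner vertex.
Let $X$ be a prefix of $Y$. The set $S(X)$ meets every path and has size at most $|L| + \ex(Y)$, so it contains at most $\ex(Y) + \iota(Y) + 2|D|$ inner vertices.
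Every vertex of $\partial(T \cup (X \cap W)) \setminus \partial T$ is new or is an inner vertex of $S(X)$.
By Lemma~\ref{lem:hier}(b),
\[
f(T \cup (X \cap W)) - f(T) \le d - \max\{j-1,0\} + 3|D|.
\]
As $W$ is not a $d$-descent at $T$, we get $3|D| > \max\{j-1,0\}$, and hence $j+1 \le 4|D|$.

Now sum over the minimal loose blocks, which occur in a common wiring.
A vertex fails to be passing in at most two of the blocks that contain it, and it leaves the boundary when $Y^T$ is added for at most one of them.
So each vertex lies in at most three of the sets $D$.
\end{proof}

\subsection{Describing a closed set}
We identify an unknown closed set $T$ by yes/no questions, starting from a known subset $C$.
The cost must depend only on what is new in $T$ compared with $C$, because the lemma will be applied many times in a row.

\begin{lemma}
\label{lem:decode}
Let $e \in C \subseteq Z$.
There is a strategy of yes/no questions, depending only on $C$ and the hierarchy of $Z$, that identifies every connected set $T$ with $C \subseteq T \subseteq Z$ that is closed in $Z$.
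It receives $\OO(p)$ positive answers and $\OO(p+q)$ negative answers, where
\[
p = |(\partial C \cup \partial T) \setminus \partial Z| + |\Sp(Z) \cap (V(T) \setminus V(C))|
\]
and $q$ is the number of edges of $Z \setminus C$ incident with $\partial C \cup \partial T$.
\end{lemma}
\begin{proof}
We maintain a set $K \subseteq T$, initially $C$.
An edge of $Z \setminus K$ is \emph{open} if it is incident with $V(K)$ and we have not been told that it lies outside $T$.
We alternate forward and backward passes until no edge is open. Then $K = T$, since $T$ is connected.

A forward pass visits the roots of the hierarchy in order. A visit to a block $Y$ proceeds as follows.
\begin{enumerate}
\item If $Y$ has no open edge, return.
\item If $L \subseteq V(K)$ and all edges incident with $L \setminus R$ lie in $K \cup Y$, add $Y$ to $K$ and return.
\item Ask whether $Y$ is loose, unless this has been asked before. If it is, visit its children in order and return.
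\item Add to $K$ the largest $X \subseteq Y \setminus K$ minimizing $f(K \cup X)$. If $Y$ has no open edge, return. Otherwise ask whether the first open edge of $Y$ lies in $T$, add it to $K$ if it does, and repeat this step.
\end{enumerate}
A backward pass is the same with the order reversed and with $L$ and $R$ exchanged.

Step 2 keeps $K \subseteq T$ by Lemma~\ref{lem:pass}.
In step 4, Lemma~\ref{lem:uncross} gives $f(T \cup X) \le f(T)$, and so $X \subseteq T$ because $Y$ is not loose.

Let $\mathcal W$ be the wiring obtained by refining all loose blocks.
A pass changes $K$ only in blocks of $\mathcal W$. It treats these blocks in order, and when it leaves a block, that block has no open edge.
By Lemma~\ref{lem:loose}, step 3 receives $\OO(p)$ positive answers, and $\mathcal W$ has $\OO(p)$ tips in $V(T) \setminus V(C)$.
Note also that $|\partial T \setminus V(C)| \le p$.
From now on, blocks and strands are those of $\mathcal W$. By Lemma~\ref{lem:hier}(a), no strand edge is incident with $\partial Z$.

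\emph{Captures.}
A vertex is \emph{captured} if it joins $V(K)$ during a forward visit to a block in which it belongs to $L$, or during a backward visit to a block in which it belongs to $R$.
We show that there are $\OO(p)$ captures.

A \emph{segment} is a maximal subpath of a strand with all edges in $T$ and all vertices in $V(T) \setminus V(C)$. It may be a single vertex.
Every captured vertex lies on a segment.
The first vertex of a segment is a tip, lies in $\partial T$, or is the successor of a vertex of $\partial C \setminus \partial Z$.
So there are $\OO(p)$ segments.

Let $v$ be the first vertex to be captured on some segment, say in a forward pass.
This pass then follows the segment to its end. Each later vertex of the segment is in $V(K)$ once its first block has been treated, and it does not belong to $L$ in that block. So it is not captured.
The earlier vertices of the segment occur only in blocks that this pass has already left. The next backward pass reaches each of them by the end of its last block, where it does not belong to $R$.
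Hence each segment has at most one capture.

In the rest of the proof we consider forward passes; backward passes are symmetric. We use the following observation.
\begin{itemize}
\item[($*$)] Suppose that at the start of a forward visit to $Y$, a vertex $u \in L \setminus R$ lies in $V(K) \setminus \partial T$ and has not been captured in this pass. Then all edges at $u$ lie in $K \cup Y$.
\end{itemize}
Indeed, all edges at $u$ lie in $T$, and $Y$ is the last block of $u$. Moreover, $u$ was in $V(K)$ by the time this pass left its first block. So its edges in earlier blocks have been added, and $e \in K$.

\emph{Positive answers in step 4.}
Consider one visit to a block $Y$. Let $K_0$ be the set $K$ after the first addition in step 4, and let $K_1$ be the set $K$ at the end of the visit.
Whenever we ask a question, $K$ is the largest minimizer of $f$ on $[K, K \cup Y]$.
So each positive answer, together with the next addition, increases $f(K)$, and there are at most
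\[
f(K_1) - f(K_0) = |\partial K_1 \setminus \partial K_0| - |\partial K_0 \setminus \partial K_1|
\]
positive answers.

A vertex $v \in \partial K_1 \setminus \partial K_0$ is not in $V(K_0)$, so it joins $V(K)$ in this visit.
Over all visits, $\OO(p)$ such vertices lie in $\partial T$ or are captured.
Any other such $v$ has an edge of $T$ outside $Y$, and so $v \in R \setminus L$.
Walk backwards from $v$ along its path, and let $u$ be the first vertex met that lies in $V(K_0) \cup \partial T \cup L$.
The edges walked over lie in $K_1 \setminus K_0$.
In particular the strand edge leaving $u$ is added in this visit, so each vertex plays the role of $u$ at most once in all forward passes.
Thus there are $\OO(p)$ cases in which $u$ is captured in this pass or lies in $\partial T$, and therefore in $\partial T \setminus \partial Z$.

In the remaining cases $u \in V(K_0)$, and so $u \in \partial K_0$.
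Also all edges at $u$ lie in $K_1$. This follows from ($*$) if $u \in L$, and otherwise from the fact that they all lie in $Y \cap T$.
So $u \in \partial K_0 \setminus \partial K_1$, and $u$ cancels $v$ in the displayed difference.
Hence step 4 receives $\OO(p)$ positive answers in total.

\emph{Negative answers.}
A negative answer in step 4 concerns an edge of $Z \setminus C$ incident with $\partial T$, so there are at most $q$ of them.
Negative answers in step 3 concern distinct blocks of $\mathcal W$, and at most $q$ of these blocks contain an edge counted by $q$.
Let $Y$ be any other such block.
It is connected and has an open edge, so $Y \subseteq T$ and $V(Y) \cap \partial T = \emptyset$. The visit in which we ask about $Y$ therefore adds all of $Y$.
The test in step 2 failed in that visit.
So a vertex of $L$ is captured in the visit, or, by ($*$), $Y$ is the last block of a captured vertex.
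There are $\OO(p)$ such blocks.
\end{proof}

\subsection{Proof of the counting lemma}
\begin{proof}[Proof of Lemma~\ref{lem:main}]
For $Z,Z' \in \mathcal F$, let $T(Z,Z')$ be the component of $Z \cap Z'$ that contains $e$. Its boundary is contained in $\partial Z \cup \partial Z'$.
We test for all ordered pairs whether $T = T(Z,Z')$ is closed in $Z'$.

Suppose that it is not. By Lemma~\ref{lem:moves}(a) we obtain a $d$-move $Y \subseteq Z'-e$ at $T$.
Some edge of $Y$ is incident with $V(T)$, and this edge is not in $Z$, since $T$ is a component of $Z \cap Z'$.
Parts (b) and (a) of Lemma~\ref{lem:moves} then give a connected $d$-move in $U$ at $Z$.

So assume that all tests succeed. We identify a uniformly random $Z \in \mathcal F$ in rounds, starting from $T_0 = \{e\}$.
In round $r$, the \emph{candidates} are the sets $Z' \in \mathcal F$ with $T(Z',Z_i) = T_i$ for all $1 \le i<r$.
Choose a candidate $Z_r$ uniformly at random. It contains $T_{r-1}$.
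Identify $T_r = T(Z,Z_r)$ by Lemma~\ref{lem:decode}, using the hierarchy of $Z_r$ and $C = T_{r-1}$.
If $T_r = Z_r$, then $Z = Z_r$ because the sizes are equal, and we stop.
Otherwise $Z_r$ is no longer a candidate. So the process ends.

Let
\[
w = \sum_r \big|\Sp(Z_r) \cap (V(T_r) \setminus V(T_{r-1}))\big|.
\]
Conditioned on the first $r-1$ rounds, $Z$ and $Z_r$ are independent and uniform among the candidates, and $T_r$ is a symmetric function of the two.
So the expectation of the $r$-th term does not change if we replace $\Sp(Z_r)$ by $\Sp(Z)$.
After this replacement the terms count disjoint subsets of $\Sp(Z)$. Therefore
\[
\mathbb E[w] \le \max_{Z \in \mathcal F} |\Sp(Z)| = \OO(k).
\]

Let $\Gamma = \bigcup_{r \ge 0} \partial T_r$.
A vertex of $\Gamma$ lies in $\partial T_r$ for the first $r$ for which it belongs to $V(T_r)$.
It is therefore an end of $e$, lies in $\partial Z$, or is counted by $w$. So $|\Gamma| \le 2 + 2k + w$.

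Say that round $r$ \emph{decides} the edges of $Z_r$ incident with $V(T_r)$.
A decided edge either lies in $T_r$, or lies in no later candidate.
Let $p_r$ and $q_r$ be the parameters of Lemma~\ref{lem:decode} in round $r$.
An edge counted by $q_r$ is incident with $\Gamma$ and is decided in round $r$, so it is never counted again.
Hence $\sum_r q_r \le \Delta |\Gamma|$.
If $v \in (\partial T_{r-1} \cup \partial T_r) \setminus \partial Z_r$, then all edges at $v$ are decided in round $r$.
Either they all lie in $T_r$, or $v$ lies in the boundary of every later candidate. In both cases $v$ is never counted in this way again.
Hence $\sum_r p_r \le |\Gamma| + w$.

The process thus receives $\OO(\Delta(k+w))$ answers, of which $\OO(k+w)$ are positive.
By Markov's inequality we can fix the random choices so that $w = \OO(k)$ for at least half of the sets $Z \in \mathcal F$.
The sequence of answers then determines $Z$.
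For a constant $c$, there are $\Delta^{\OO(k)}$ binary strings of length at most $c\Delta k$ with at most $ck$ ones. So $|\mathcal F| \le \Delta^{\OO(k)}$.
\end{proof}

Randomness was used only to bound $|\mathcal F|$. The algorithm of Lemma~\ref{lem:main} is deterministic.

\section{The algorithm}
\label{sec:alg}

\subsection{Overview}
\begin{definition}
Let $f(A) \le k$ and $d = k - f(A)$.
The set $A$ is \emph{settled in $U$} if there is no $C \subseteq A$ with $A \setminus C \subseteq U$, $\co A \leads{d} \co C$, and $f(C) < f(A)$.
A \emph{library for $U$} is a set $\mathcal L$ of connected sequences of edges of $U$ with the following property: whenever a set $A$ is settled in $U$ and has a $(k-f(A))$-descent in $U$, some member of $\mathcal L$ is a $(k-f(A))$-move at $A$.
\end{definition}

\begin{lemma}
\label{lem:stage}
Given a library $\mathcal L$ for $U$ and an edge $e \notin U$, one can compute in time $\Delta^{\OO(k)} (m + |\mathcal L|)^{\OO(1)}$ a library for $U+e$ of size at most $|\mathcal L| + \Delta^{\OO(k)} m$.
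\end{lemma}

We prove this lemma in the next three subsections and then deduce Theorem~\ref{the:main}.

\subsection{The tables}
For some pairs $(Z,d)$ with $0 \le d \le k$ we keep a \emph{table}.
For each type, it stores a plan of least height among the $d$-plans for $Z$ of that type that have been offered to it.
A triple $(A,B,d)$ with $A \subseteq B$ is \emph{recorded} if the table $(B \setminus A, d)$ stores a plan of height at most $k - f(A)$ whose type is the type of $B \setminus A$ at $A$.

Tables are filled by the operation $\mathrm{Extend}(Z,d,Y,d')$.
Here $d \le d' \le k$, and $Y$ is a non-empty sequence in $U \setminus Z$ such that $Z \cup Y$ is connected.
The operation does nothing if $f(Z \cup Y) > 2k$.
Otherwise it tries all \emph{patterns}.
A pattern imposes conditions on a set $A \subseteq \co Z$. For each vertex $v \in \partial Z \cup \partial(Z \cup Y)$ and each of the two classes $Y$ and $\co{Z \cup Y}$, it requires one of the following of the edges of that class at $v$:
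\begin{itemize}
\item all of them lie in $A$;
\item none of them lies in $A$;
\item one specified edge lies in $A$ and another specified edge does not.
\end{itemize}
There are $\Delta^{\OO(k)}$ patterns.

For each satisfiable pattern, compute a set $A^*$ that minimizes $f$ subject to it.
If the table $(Z,d)$ has a plan with the type of $Z$ at $A^*$, use its ordering as a sweep from $A^*$ to $B^* = A^* \cup Z$.
With parameter $d'$, absorb $Y \setminus A^*$ at $B^*$, and absorb $Y \cap A^*$ at $\co{A^*}$.
If both succeed, we get a sweep from $A^* \setminus Y$ to $B^* \cup Y$.
If its width is at most $k$, then it is a $d'$-plan, and we offer it to the table $(Z \cup Y, d')$.

\begin{lemma}
\label{lem:extend}
Let $(A,B,d)$ be recorded, let $Z = B \setminus A$, and suppose $f(A), f(B) \le k-d'$. Assume one of the following.
\begin{enumerate}
\item[(i)] $Y$ is a $d'$-move at $Z$.
\item[(ii)] $Y = Y_0 \setminus B$ for a $d'$-move $Y_0$ at a subset of $B$.
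\item[(iii)] $Y$ is a $d'$-move at $\co A$.
\end{enumerate}
Then $(A \setminus Y, B \cup Y, d')$ is recorded after $\mathrm{Extend}(Z,d,Y,d')$.
\end{lemma}
\begin{proof}
Consider a pattern satisfied by $A$, and the set $A^*$ computed for it.
The pattern determines the type of $Z$ at $A$ and the type of $Z \cup Y$ at $A \setminus Y$.
It also determines what the vertices of $\partial Z \cup \partial(Z \cup Y)$ contribute to $f(A)$ and to $f(A \setminus Y)$.
Every other vertex has all of its edges in just one of $Z$, $Y$, and $\co{Z \cup Y}$.
So $A^*$ minimizes the contributions of the vertices inside $Y$ and of the vertices inside $\co{Z \cup Y}$ separately. It follows that
\[
f(A^*) \le f(A) \qquad \text{and} \qquad f(A^*) - f(A^* \setminus Y) \le f(A) - f(A \setminus Y).
\]

In case (i) both absorptions succeed, because $B^*$ and $\co{A^*}$ contain $Z$.
In case (ii) we have $A \cap Y = \emptyset$, so no vertex inside $Y$ contributes to $f(A^*)$.
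Each component of $Y$ meets $\partial Z$, where the pattern excludes its edges, so $A^* \cap Y = \emptyset$.
Then $Y$ has the same type at $B^*$ as at $B$, and the absorption succeeds by locality.
Case (iii) is symmetric.

As $f(B^*) - f(A^*) = f(B) - f(A)$, each of the three parts of the new sweep has width at most $f(A^*) + k - f(A)$.
By the displayed inequalities, its width is at most $k$ and its height is at most $k - f(A \setminus Y)$.
\end{proof}

\subsection{Adding one edge}
We initialize the table $(\{e\},0)$ as follows. For each pattern with $Z = \{e\}$ and $Y = \emptyset$, we offer the sweep from $A^*$ to $A^*+e$ if its width is at most $k$.
Then every triple $(M,M+e,0)$ with $e \notin M$ and $f(M), f(M+e) \le k$ is recorded.

Next, for $t = 1, \dots, m$ and for $d = 0, \dots, k$, let $\mathcal F$ consist of the sets $Z$ of size $t$ whose table $(Z,d)$ is non-empty, and do the following.
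\begin{enumerate}
\item As long as Lemma~\ref{lem:main} returns a set $Z \in \mathcal F$ and a move $Y$, call $\mathrm{Extend}(Z,d,Y,d)$ and remove $Z$ from $\mathcal F$. We say that $(Z,d)$ is \emph{pruned by $Y$}. The remaining tables \emph{survive}.
\item For each surviving $(Z,d)$, each $d' \in \{d, \dots, k\}$, and each $Y_0 \in \mathcal L$ that shares a vertex with $Z$ and is not contained in $Z$, call $\mathrm{Extend}(Z,d,Y_0 \setminus Z,d')$.
\item For each plan in a surviving table $(Z,d)$ and each $d_0 \in \{0, \dots, k\}$, start at the first state of the plan. Add members of $\mathcal L$ that are contained in $Z$ and are $d_0$-moves at the current set, as long as there are any. If the rest of $Z$, in the order of the plan, is a $d_0$-descent at the set reached, extract a connected $d_0$-move from it and output this move.
\end{enumerate}
The new library consists of $\mathcal L$ and the output moves.

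By Lemma~\ref{lem:main}, at most $\Delta^{\OO(k)} m$ tables survive. Each stores at most $3^{2k}$ plans, so $\Delta^{\OO(k)} m$ moves are output.
A surviving table offers plans to at most $(k+1)|\mathcal L|$ tables. A pruned table offers plans to only one table, which belongs to a larger set.
Hence there are at most $\Delta^{\OO(k)} m^2 (|\mathcal L|+1)$ non-empty tables, and the running time is as claimed in Lemma~\ref{lem:stage}.

\subsection{Correctness}
\begin{proof}[Proof of Lemma~\ref{lem:stage}]
It remains to show that the result is a library for $U+e$.
Let $A_0$ be settled in $U+e$. Put $s = f(A_0)$ and $d_0 = k-s$, and suppose that $A_0$ has a $d_0$-descent in $U+e$.
If it has one in $U$, then $\mathcal L$ already contains a suitable move.
So assume that it has none in $U$.

Let $Q$ be an inclusion-minimal set with $\co{A_0} \leads{d_0} \co Q$ and $A_0 \setminus Q \subseteq U$.
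Then $f(Q) = s$, since $A_0$ is settled. By Lemma~\ref{lem:moves}(c), $f \ge s$ on $[Q,A_0]$.
Reversing the moves gives a sweep from $Q$ to $A_0$ of width at most $k$.
We note three facts.
\begin{enumerate}
\item[(F1)] \emph{If $Q \subseteq X$, $\co X \leads{d_0} \co C$, and $X \setminus C \subseteq U$, then $Q \subseteq C$.}
This follows from Lemma~\ref{lem:moves}(c) and the minimality of $Q$.
\item[(F2)] \emph{If a sweep in $U$ of width at most $k$ leads from $Q$ to a set $X$ with $f(X) \le s$, then $X \subseteq A_0$, and so $f(X) = s$.}
Otherwise, uniting its states with $A_0$ would give a $d_0$-descent at $A_0$ in $U$.
\item[(F3)] \emph{If $P \in [Q,A_0]$ and $f(P) = s$, then adding $d_0$-moves from $\mathcal L$ to $P$ as long as possible always ends at $A_0$.}
Indeed, by Lemma~\ref{lem:moves}(b) every such move stays inside $A_0$, so the value of $f$ remains $s$.
The current set is settled in $U$ by (F1).
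Unless it equals $A_0$, it has a $d_0$-descent in $U$, obtained by uniting it with the states of the sweep from $Q$ to $A_0$.
\end{enumerate}

A \emph{route} is a sweep in $U+e$ of width at most $k$ from $Q$ to a set that contains $e$ and has value at most $s$.
Routes exist. The \emph{cost} of a route is $f(M) + f(M+e)$, where $M$ is its last state that avoids $e$.
A \emph{configuration} is a tuple $(A,M,B,d)$ such that
\begin{itemize}
\item some route of minimum cost passes through $A$, $M$, $M+e$, and $B$ in this order, where $e \notin M$;
\item $\co M \leads{d} \co A$ and $M+e \leads{d} B$;
\item $f(A), f(B) \le k-d$, and $(A,B,d)$ is recorded.
\end{itemize}
A route of minimum cost gives a configuration $(M,M,M+e,0)$.
For a configuration we write $Z = B \setminus A$ and $d' = k - \max\{f(A), f(B)\}$.
By (F2) we have $f(A) \ge s$, and so $d \le d' \le d_0$.

\emph{Rerouting.}
Suppose that $\co A \leads{d'} \co{A'}$ and $B \leads{d'} B'$, by moves in $U$.
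Then $Q \subseteq A'$ by (F1).
Intersect the states before $A$ with $A'$, unite the states after $B$ with $B'$, and fill the two gaps with the given moves.
By Lemmas~\ref{lem:uncross} and~\ref{lem:moves}(c), this is a route through $A'$, $A$, $M$, $M+e$, $B$, and $B'$. It has the same cost.

\emph{The ends are settled.}
We claim that $\co A$ is settled in $U$, and that $B$ is settled in $U$ if $f(B) \ge s$.
Suppose that $C \subseteq B$ witnesses that $B$ is not settled.
Then $e \in C$, and $Q \subseteq C$ by (F1).
Intersect the states up to $B$ with $C$, and then go from $C$ to $B$ by reversing the witnessing moves.
This is a route, and $f(M \cap C) \le f(M)$.
Since $B$ minimizes $f$ on $[M+e,B]$, we also have
\[
f((M+e) \cap C) \le f(M+e) + f(C) - f((M+e) \cup C) \le f(M+e) + f(C) - f(B) < f(M+e).
\]
This contradicts the minimality of the cost.
If $\co A$ is not settled, then $A \leads{k-f(A)} C$ by moves in $U$, for some $C$ with $f(C) < f(A)$.
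Go from $A$ to $C$ and unite the remaining states with $C$.
The symmetric computation, using that $A$ minimizes $f$ on $[A,M]$, again gives a cheaper route.

\emph{Advancing a configuration.}
If $(Z,d)$ is pruned by $Y$, then $(A \setminus Y, M, B \cup Y, d)$ is a configuration, by Lemma~\ref{lem:moves}(c), rerouting, and Lemma~\ref{lem:extend}(i).
If $(Z,d)$ survives, we choose a sequence $Y_0 \in \mathcal L$ in each of the following three cases.
\begin{enumerate}
\item Suppose $f(B) > s$ and $f(B) \ge f(A)$. The rest of the route is a $d'$-descent at $B$ in $U$, and $B$ is settled. Let $Y_0 \in \mathcal L$ be a $d'$-move at $B$.
\item Suppose $f(A) > s$ and $f(A) > f(B)$. The reversed beginning of the route is a $d'$-descent at $\co A$ in $U$, and $\co A$ is settled. Let $Y_0 \in \mathcal L$ be a $d'$-move at $\co A$.
\item Suppose $f(A), f(B) \le s$ and $A_0 \not\subseteq B$. By (F2) and (F3), $d' = d_0$, and $d_0$-moves from $\mathcal L$ lead from $A$ to $A_0$. Let $Y_0$ be the first of them that is not contained in $B$. It is a move at a set in $[A,B]$, and $Y_0 \setminus B = Y_0 \setminus Z$.
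\end{enumerate}

If $Y_0$ shares a vertex with $Z$, then $(A \setminus Y_0, M, B \cup Y_0, d')$ is a configuration, by Lemma~\ref{lem:moves}(c), rerouting, and Lemma~\ref{lem:extend}(ii) or (iii).

If it does not, we \emph{shift} the configuration. In cases 1 and 3 we add $Y_0$ to all states from $A$ to $B$, and in case 2 we remove it from them.
As $Y_0$ and $Z$ are vertex-disjoint, the type of $Z$ is unchanged, and $f$ drops by the same non-negative amount on all of these states.
For the same reason, $Y_0$ is a $d'$-move at both $A$ and $B$ in cases 1 and 3, and at both $\co A$ and $\co B$ in case 2.
So this move joins the shifted part to the old route at one end, and rerouting completes it at the other end.
The cost does not increase, and the shifted tuple is a configuration with the same $Z$ and $d$.

Throughout this process $f(A)$ and $f(B)$ never increase, and $Z$ never shrinks.
While none of the three changes, all steps are shifts in the same direction.
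So the process stops, at a configuration in which $(Z,d)$ survives, $f(A), f(B) \le s$, and $A_0 \subseteq B$.
By (F2), also $A \subseteq A_0$ and $f(A) = s$.

\emph{The output.}
Consider step 3 of the algorithm for the parameter $d_0$ and the plan that records this last triple $(A,B,d)$.
By locality we may assume that the plan starts at $A$. Its width is then at most $k$.
By (F3), and since $A_0 \setminus A \subseteq Z$, adding moves from $\mathcal L$ leads exactly to $A_0$.
By Lemma~\ref{lem:uncross}, the rest of $Z$ is a sweep of width at most $k$ from $A_0$ to $B$.
It contains $e$, and $f(B) \le s$, so it is a $d_0$-descent at $A_0$.
Hence a connected $d_0$-move at $A_0$ is output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
The empty family is a library for $\emptyset$.
Applying Lemma~\ref{lem:stage} once for each edge gives a library for $E$ in time $\Delta^{\OO(k)} m^{\OO(1)}$, since all libraries have size at most $\Delta^{\OO(k)} m^2$.
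The set $\emptyset$ is settled. Because $G$ is connected, the $k$-descents at $\emptyset$ are exactly the orderings of $E$ of width at most $k$.
So the linear-width is at most $k$ if and only if the library contains such an ordering.
The theorem follows from Lemma~\ref{lem:double}, which replaces $k$ by $k+1$ and $\Delta$ by $2\Delta$.
\end{proof}

\section{Conclusion}
\label{sec:conc}
We showed that optimal path decompositions of bounded-degree graphs can be computed in time $2^{\OO(k)} n^{\OO(1)}$, and in time $\Delta^{\OO(k)} n^{\OO(1)}$ in general.

We were not able to remove the dependency on $\Delta$, and it cannot be removed from Lemma~\ref{lem:main}.
To see this, take a star with $\Delta > k \ge 2$ edges, one of which is $e$, and attach a triangle at each leaf.
The edge $e$ together with any $k-2$ other edges of the star has a $0$-plan, which starts from the union of the triangles at those $k-2$ leaves.
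None of these $\binom{\Delta-1}{k-2}$ sets has a $0$-move.
An extension to all graphs therefore seems to need a global argument that limits which branches at a vertex of high degree are interrupted in an optimal solution.

It would also be interesting to make the dependency on $n$ linear, as in~\cite{Fur,Kor}, and to find an analogue of Lemma~\ref{lem:main} for other connectivity functions; see~\cite{KO} for the path-width problem in that generality.

\begin{thebibliography}{99}
\small

\bibitem{Anand} A.~Anand. Greedy region growing: Improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237.

\bibitem{BD} P.~Bellenbaum and R.~Diestel. Two short proofs concerning tree-decompositions. \emph{Comb. Probab. Comput.}, 11:541--547, 2002.

\bibitem{BS} D.~Bienstock and P.~Seymour. Monotonicity in graph searching. \emph{J. Algorithms}, 12:239--245, 1991.

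\bibitem{Bod} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.}, 25:1305--1317, 1996.

\bibitem{BDDFLP} H.~L. Bodlaender, P.~G. Drange, M.~S. Dregi, F.~V. Fomin, D.~Lokshtanov, and M.~Pilipczuk. A $c^k n$ 5-approximation algorithm for treewidth. \emph{SIAM J. Comput.}, 45:317--378, 2016.

\bibitem{BK} H.~L. Bodlaender and T.~Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. \emph{J. Algorithms}, 21:358--402, 1996.

\bibitem{BT} H.~L. Bodlaender and D.~M. Thilikos. Computing small search numbers in linear time. In \emph{IWPEC}, pages 37--48, 2004.

\bibitem{CLL} J.~Chen, Y.~Liu, and S.~Lu. An improved parameterized algorithm for the minimum node multiway cut problem. \emph{Algorithmica}, 55:1--13, 2009.

\bibitem{DF} R.~G. Downey and M.~R. Fellows. \emph{Parameterized Complexity}. Springer, 1999.

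\bibitem{EST} J.~A. Ellis, I.~H. Sudborough, and J.~S. Turner. The vertex separation and search number of a graph. \emph{Inf. Comput.}, 113:50--79, 1994.

\bibitem{Fur} M.~F\"urer. Faster computation of path-width. In \emph{IWOCA}, 2016. arXiv:1606.06566.

\bibitem{Kit} K.~Kitsunai, Y.~Kobayashi, K.~Komuro, H.~Tamaki, and T.~Tano. Computing directed pathwidth in $O(1.89^n)$ time. \emph{Algorithmica}, 75:138--157, 2016.

\bibitem{KN} Y.~Kobayashi and Y.~Nakahata. A note on exponential-time algorithms for linearwidth. arXiv:2010.02388.

\bibitem{Kor} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth. In \emph{FOCS}, 2021.

\bibitem{KL} T.~Korhonen and D.~Lokshtanov. An improved parameterized algorithm for treewidth. In \emph{STOC}, 2023. arXiv:2211.07154.

\bibitem{KO} T.~Korhonen and S.~Oum. Branch-width of connectivity functions is fixed-parameter tractable. arXiv:2601.04756.

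\bibitem{Marx} D.~Marx. Parameterized graph separation problems. \emph{Theor. Comput. Sci.}, 351:394--406, 2006.

\bibitem{MS} B.~Monien and I.~H. Sudborough. Min cut is NP-complete for edge weighted trees. \emph{Theor. Comput. Sci.}, 58:209--229, 1988.

\bibitem{Nag} H.~Nagamochi. Linear layouts in submodular systems. In \emph{ISAAC}, 2012.

\bibitem{Tam} H.~Tamaki. A polynomial time algorithm for bounded directed pathwidth. In \emph{WG}, 2011.

\bibitem{Tan} J.~Tan. Subexponential algorithms for vertex-ordering problems. arXiv:2612.48266.

\end{thebibliography}

\end{document}
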